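\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\bS}{{\mathbf S}}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sM}{{\mathcal M}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sT}{{\mathcal T}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\fF}{{\mathfrak F}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Aut}{{\rm Aut}}

\title{Nondeformability of the Freudenthal variety}
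\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is conjectured that an irreducible Hermitian symmetric space of compact type cannot specialize to any other compact complex manifold. Siu proved this for projective spaces, Hwang for hyperquadrics, and Hwang and Mok for all such spaces when the limit is K\"ahler. We prove it for the Freudenthal variety ${\rm E}_7/P_7$, with no assumption on the limit. The main task is to identify the variety of minimal rational tangents of a Moishezon manifold which may contain rational curves of nonpositive degree. We control such curves by applying the Riemann--Roch theorem to surfaces swept out by lines.
\end{abstract}

\maketitle

\section{Introduction}

All manifolds and maps are complex analytic, and $\BP V$ is the space of lines in a vector space $V$. A point is very general if it avoids a suitable countable union of proper subvarieties.

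The subject of this paper is the Freudenthal variety $\bS={\rm E}_7/P_7\subset\BP^{55}$, the exceptional Hermitian symmetric space of dimension 27. Following Kodaira and Spencer \cite{KS}, it has been conjectured that every irreducible Hermitian symmetric space of compact type is rigid under arbitrary deformation as a complex manifold (see the introduction of \cite{HM98}). Siu \cite{Si} proved this for projective spaces and Hwang \cite{Hw95} for hyperquadrics. For the other spaces, the best result in the literature is the following theorem of Hwang and Mok \cite{HM98}.

\begin{theorem}\label{t.HM}
Let $R$ be an irreducible Hermitian symmetric space of compact type. Let $\pi:\sX\to\Delta$ be a proper submersion onto the unit disc whose fibers $X_t$, $t\neq0$, are biholomorphic to $R$. If $X_0$ is K\"ahler, then it is biholomorphic to $R$.
\end{theorem}

Without a K\"ahler assumption, nondeformability has recently been proved for Moishezon manifolds of nonnegative Kodaira dimension \cite{Li}, by a method that needs pluricanonical forms. The preprint \cite{Ku}, which we do not use, addresses all rational homogeneous spaces of Picard number 1. In that generality rigidity is now known to fail, by an example of Pasquier and Perrin \cite{PP}.

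Where is the K\"ahler assumption needed in Theorem \ref{t.HM}? It ensures that lines on $X_t$ specialize to irreducible curves. The spaces of lines through a general section of $\pi$ then form a smooth projective family, from which one finds the variety of minimal rational tangents (VMRT) of $X_0$. In general $X_0$ is only Moishezon. A line may then break into curves of positive, zero and negative degrees, and it is not even clear that a curve of degree 1 passes through a general point. Our goal is to overcome this for $\bS$.

\begin{theorem}\label{t.main}
Let $\pi:\sX\to\Delta$ be a proper submersion from a complex manifold onto the unit disc. If $X_t=\pi^{-1}(t)$ is biholomorphic to $\bS$ for each $t\neq0$, then so is $X_0$.
\end{theorem}

Our substitute for a K\"ahler class is the topological identity $\ch_2(X_0)=4L^2$, where $L$ generates the Picard group. The use of $\ch_2$ on ruled surfaces goes back to de Jong and Starr \cite{dJS} and to Araujo and Castravet \cite{AC}. After preliminaries in Section \ref{s.X}, we use it in Section \ref{s.lines} to find curves of degree 1 on $X_0$ with the expected normal bundle. Section \ref{s.RR} bounds the degenerations in a one-parameter family of such curves. In Section \ref{s.planes}, we study rational maps $\BP^2\dasharrow X_0$ of degree 1, called planes. The key result is Theorem \ref{t.free} in Section \ref{s.free}: along a suitable line, these maps have no base points. Otherwise, we would find both a large affine family and a compact family of lines through one point, which are forced to intersect in a curve. Section \ref{s.proof} deduces Theorem \ref{t.main}, adapting the arguments of \cite{HM98}.

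The dimension estimates in Section \ref{s.free} depend on the numerical invariants of $\bS$. They do not settle the conjecture for the classical series of higher rank.

\section{Basic properties of the central fiber}\label{s.X}

We recall some facts on $\bS$ (see \cite{HM98} and \cite{LM}). It has $b_2=b_4=1$ and index 18. Its VMRT is the Cayley plane $\Sigma\subset\BP^{26}$, of dimension 16 and index 12. Any two points of $\Sigma$ are joined by a chain of two lines, and the tangent lines of $\Sigma$ span $\wedge^2\C^{27}$. The VMRT of $\Sigma$ is the spinor tenfold $\Sigma'\subset\BP^{15}$, whose secant lines fill $\BP^{15}$. By Proposition 1.3 of \cite{AC}, the class $\ch_2(\bS)$ is $12-16/2=4$ times the square of the hyperplane class.

Throughout, $\sX$ is as in Theorem \ref{t.main} and $X:=X_0$. We shrink $\Delta$ when necessary.

\begin{lemma}\label{l.X}
\begin{itemize}
\item[(i)] $X$ is a uniruled Moishezon manifold with $H^0(X,\Omega^p)=0$ for $p>0$. Its Picard group is generated by a big line bundle $L$, which extends to $\sX$. We have $c_1(X)=18L$ and $\ch_2(X)=4L^2$.
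\item[(ii)] There is a Zariski open $U\subset X$, with complement of codimension at least 2, which is embedded by $|mL|$ for some $m>0$. In particular, an irreducible curve meeting $U$ has positive $L$-degree.
\end{itemize}
\end{lemma}

\begin{proof}
By semicontinuity $-K_X$ is big. So $X$ is Moishezon, and it is uniruled by \cite{BDPP}. The Hodge decomposition holds on $X$, so its Hodge numbers are those of $\bS$. The rest of (i) follows from the exponential sequence and the differentiable triviality of $\pi$. For (ii), take the set $U$ over which a projective modification of $X$ is an isomorphism, and push forward a very ample linear system.
\end{proof}

We regard $X$ as a smooth proper algebraic space.

\begin{definition}
The {\em degree} of a nonconstant map $f:\BP^1\to X$ is $\deg f^*L$. Its {\em type} is the sequence $a_1\geq\dots\geq a_{27}$ with $f^*TX\cong\bigoplus\sO(a_i)$. It is {\em free} if $a_{27}\geq0$, and a {\em line} if it is free of degree 1. A line is {\em standard} if $f^*TX\cong\sO(2)\oplus\sO(1)^{16}\oplus\sO^{10}$. Fix $o\in\BP^1$. We write $\sH_x$ for the 18-dimensional manifold of lines with $f(o)=x$.
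\end{definition}

We use the deformation theory of Chapters I and II of \cite{Ko}. All rational curves through a very general point are free. A free curve deforms to $X_t$, and its general deformation in $X$ avoids a given subset of codimension 2. For a morphism $F:Y\to X$ from a smooth projective curve or surface and an effective divisor $D\subset Y$, the deformations of $F$ fixing $F|_D$ satisfy
\begin{equation}\label{e.def}
\dim_F\Hom(Y,X;D)\geq h^0(F^*TX(-D))-h^1(F^*TX(-D)).
\end{equation}
Suppose that $F|_D$ deforms to $X_t$ and that $F$ is nonconstant on an irreducible curve of degree 0. Then {\em the bound \eqref{e.def} improves by one}. Indeed, the improved bound holds for deformations in $\sX$, and these must stay in $X$.

\section{Existence of standard lines}\label{s.lines}

For $a,v\in\Z^{27}$, put
$$\langle a,v\rangle=\sum a_iv_i-8\cdot\frac{\sum a_i}{18}\cdot\frac{\sum v_i}{18},\qquad q(a)=\langle a,a\rangle.$$
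The form $q$ is positive definite by the Cauchy--Schwarz inequality, and is integral on the types of rational curves. It takes over the role of the degree in bend-and-break.

\begin{lemma}\label{l.descent}
Let $C$ be a section with $C^2=2$ of the Hirzebruch surface ${\mathbb F}_2$. Let $F:{\mathbb F}_2\dasharrow X$ be holomorphic along $C$. If $F$ restricts to free curves of type $a$ on $C$ and of type $v$ on a general fiber $V$, then $q(v)<q(a)$.
\end{lemma}

\begin{proof}
The argument is that of Bogomolov's inequality. Let $Y$ be the minimal resolution of $F$ and let $\sT$ be the pull-back of $TX$ to $Y$. Choose a flag of saturated subsheaves $\sT_i\subset\sT$ with $\sT_i|_V\cong\sO(v_1)\oplus\dots\oplus\sO(v_i)$. Put $M_i=c_1(\sT_i/\sT_{i-1})$, $g_i=M_i\cdot C$, $d=L\cdot C$ and $d'=L\cdot V$. Then
$$M_i=v_iC+(g_i-2v_i)V+R_i,\qquad L=d'C+(d-2d')V+R,$$
where $R_i,R$ lie in the negative definite span of the exceptional curves and $\sum R_i=18R$. Thus $\sum R_i^2\leq12R^2$. From $8L^2=2\ch_2(\sT)\leq\sum M_i^2$ we obtain
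$$q(v)\leq\sum v_ig_i-8dd'+2R^2\leq\langle a,v\rangle,$$
because $g_1+\dots+g_i\leq a_1+\dots+a_i$, with equality for $i=27$. Hence $q(a-v)\leq q(a)-q(v)$.

Suppose $q(v)\geq q(a)$. Then $v=a$ and equality holds throughout, so the $\sT_i$ are subbundles and $R_i=0$. The bundle $\sT$ is trivial on every exceptional curve, so $Y={\mathbb F}_2$. Whenever $a_i>a_{i+1}$, the bundle $\sT_i|_C$ is the sum of the first $i$ summands of $\sT|_C$. Thus $\sT$ is filtered by bundles $W$ that restrict to $\sO(c)^r$, for some $c\geq0$, both on $C$ and on every fiber. As $W(-cC)$ is a pull-back from the base, $W$ restricts to $\sO(-c)^r$ on the negative section. So $\sT$ has no positive summand on that section, which is therefore contracted. This forces $a=0$, a contradiction.
\end{proof}

\begin{proposition}\label{p.line}
There is a line on $X$.
\end{proposition}

\begin{proof}
Take a free curve $f$ whose type minimizes $q$. Since $q$ does not increase under generization, we may assume that $f$ passes through a very general point. Deform it to curves $f_\nu$ on $X_{t_\nu}\cong\bS$, with $0\neq t_\nu\to0$.

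Choose a coordinate $z$ such that $f_\nu$ is immersive at $0$, with a local lift $\hat f(z)=v_0+zv_1+\cdots$ to $\C^{56}$. The nilradical of the stabilizer of $[v_0]$ contains a root vector $\xi$ with $\xi v_1=-v_0$. We have $\xi v_0=0$, and $\xi^2=0$ on $\C^{56}$. Write $\xi\hat f=-z\hat f+z^2\eta(z)$ and set
$$\Phi_\nu(z,w)=\exp\big((z^{-1}-w^{-1})\xi\big)f_\nu(z)=[\hat f(z)+(w-z)\eta(z)].$$
This rational map from $\BP^1\times\BP^1$ is holomorphic along the diagonal and restricts to $f_\nu$ there. It has degree 1 in $w$.

Let $Q_\rho=\{x_0x_1-x_2^2=\rho^2x_3^2\}\subset\BP^3$ and $C=\{x_3=0\}\cap Q_\rho$. Identify $(Q_1,C)$ with $\BP^1\times\BP^1$ and its diagonal, and $Q_\rho$ with $Q_1$ for $\rho\neq0$ by scaling $x_3$. Near $C$, use the coordinates $x_2/x_i$ and $\zeta=x_3/x_i$, $i=0,1$. Cover $C$ by finitely many small discs, and expand $\Phi_\nu=\sum c_{\nu,j}\zeta^j$ over them in charts of $\sX$. On $Q_\rho$ the coefficients become $\rho^jc_{\nu,j}$.

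Fix $J$ with $H^0(f^*TX(-2j))=0$ for $j>J$. Let $\rho_\nu\leq1$ be maximal such that $|\rho_\nu^jc_{\nu,j}|\leq1$ on the closed discs for $1\leq j\leq J$. Then the rescaled coefficients of every order are bounded in $\nu$. For otherwise, at the lowest unbounded order $j$, dividing by the supremum and passing to a limit would give a nonzero section of $f^*TX(-2j)$. So along a subsequence $\rho_\nu\to\rho$, and the maps converge to a formal map $F$ from the completion of $Q_\rho$ along $C$ to $X$. The curve $C$ is the inverse image of a line under a finite map $Q_\rho\to\BP^2$, so formal meromorphic functions along $C$ are rational (Theorems 2.7 and 3.3 of \cite{HiMa}). Thus $F$ is a rational map, holomorphic along $C$.

If $\rho=0$, some coefficient of positive order is nonzero. So $F$ is nonconstant on a general ruling of the cone $Q_0$. This ruling is free, and Lemma \ref{l.descent} contradicts the choice of $f$. Hence $\rho\neq0$. The bidegree of a line bundle on $\BP^1\times\BP^1$ is determined by its restriction to the first infinitesimal neighborhood of the diagonal. So $F$ has degree 1 in $w$, and a general such ruling is a line.
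\end{proof}

\begin{proposition}\label{p.standard}
A general member of each component of the space of lines on $X$ is standard.
\end{proposition}

\begin{proof}
Suppose that its type $a$ is not standard, and put $k=a_1\geq2$. By generic smoothness, the line moves nontrivially with $k$ distinct points $x_1,\dots,x_k\in U$ fixed. Semistable reduction gives a smooth surface $p:Y\to B$ with nodal fibers of genus 0, a generically finite morphism $F:Y\to X$, and sections $\sigma_j$ contracted to $x_j$. We may assume that $F$ is nonconstant on the end components of each fiber. Since $\sigma_j^2<0$ for all $j$, there is a singular fiber.

Each node $\nu$ cuts its fiber into two parts. Exactly one of them, say $D_\nu$, has degree $-e_\nu\leq0$. Suppose it meets $k\lambda_\nu$ of the sections, and put
$$y_\nu=e_\nu+\lambda_\nu,\qquad w_\nu=\tfrac{k}{k-1}\lambda_\nu(1-\lambda_\nu),\qquad\alpha_\nu=\lfloor2y_\nu/3\rfloor.$$
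Note that $w_\nu\leq\min(\lambda_\nu,1/2)$. The $D_\nu$ are mutually orthogonal with $D_\nu^2=-1$. Choose a line bundle $A$ of degree $-1$ on the fibers with $A\cdot D_\nu=\alpha_\nu$. Let $\bar A$ be the average of the $A\cdot\sigma_j$, and let $\omega=\omega_{Y/B}$ and $\sT=F^*TX$. The number of nodes separating $\sigma_i$ from $\sigma_j$ is $-\sigma_i^2-\sigma_j^2$, so the average of $-\sigma_j^2$ is $\sum w_\nu$. Expanding divisors in terms of $\sum\sigma_j$, a fiber and the $D_\nu$, we get
$$L^2=\sum(w_\nu/k-y_\nu^2),\qquad A\cdot(A-\omega)=-\sum\alpha_\nu(\alpha_\nu+1),$$
$$L\cdot(2A-\omega)=2\bar A+\sum\big(y_\nu(2\alpha_\nu+1)-w_\nu\big).$$
By Riemann--Roch, $2\deg Rp_*(\sT\otimes A)-36\bar A$ is the sum over the nodes of
$$8(w/k-y^2)+18\big(y(2\alpha+1)-w\big)-27\alpha(\alpha+1).$$
If $e=0$, this equals $10(\lambda-w)\geq0$. If $e\geq1$, it is at least $4y^2-18w\geq4(1+w)^2-18w\geq0$, because $18y(2\alpha+1)-27\alpha(\alpha+1)\geq12y^2$. Therefore
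\begin{equation}\label{e.lower}
\deg Rp_*(\sT\otimes A)\geq18\bar A.
\end{equation}

Split $\sT$ on one general fiber. The summands with $a_i\geq j$ define a quotient of $T_{x_j}X$, of dimension $r_j$ say, with $\sum r_j=18$. Let $\sG\subset\sT\otimes A$ be the kernel of the projections to these quotients along the $\sigma_j$. It is $\sO(-1)^{27}$ on a general fiber. So
$$\deg Rp_*(\sT\otimes A)=\sum r_jA\cdot\sigma_j-{\rm length}\,R^1p_*\sG.$$
The dual graph of a singular fiber is a tree, so some component $\Gamma$ lies in $D_\nu$ for each of its nodes $\nu$. If there are $n$ of them, then $L\cdot\Gamma\leq1-n$ and $A\cdot\Gamma\geq n-1$. Thus $F|_\Gamma$ is nonconstant of nonpositive degree, and $\Gamma$ misses the $\sigma_j$ by Lemma \ref{l.X}. A nonzero section of $T\Gamma\otimes A$ vanishing at the nodes extends by zero to a section of $\sG$ on the fiber. Hence $R^1p_*\sG\neq0$. Averaging over the orderings of the sections contradicts \eqref{e.lower}.
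\end{proof}

\section{Riemann--Roch for families of lines through a point}\label{s.RR}

\begin{setup}\label{setup}
Let $N$ be a line bundle of degree $-k$ on a smooth projective curve $B$, and let $\sigma\subset\BP(\sO\oplus N)$ be its zero section. Let $F:\BP(\sO\oplus N)\dasharrow X$ be holomorphic along $\sigma$ and contract it to a point $x$. Assume that $F$ restricts to a line of type $v$ on a general fiber.

Let $p:Y\to B$ be the minimal resolution of $F$, obtained by blowing up points $p_i$, possibly infinitely near, with total exceptional divisors $E_i$. Then $F^*L\equiv H-\sum b_iE_i$, where $H$ is the pull-back of the section at infinity. We call $b_i$ the {\em weight} of $p_i$.

Put $\epsilon(b)=\lceil2b/3\rceil$ for $b\geq0$ and $\epsilon(b)=1-\epsilon(-b)$ for $b<0$. Define
$$A=-H+\sum\epsilon(b_i)E_i,\qquad\varphi(b)=9b(2\epsilon-1)-4b^2-\tfrac{27}{2}\epsilon(\epsilon-1),$$
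with $\epsilon=\epsilon(b)$. Then $\varphi(0)=0$, $\varphi(\pm1)=5$, $\varphi(\pm2)=11$ and $\varphi(b)\geq2b^2$.

Let $\sT=F^*TX$ and choose a general frame $s_1,\dots,s_{27}$ of $TX$ near $x$. Let $\sG\subset\sT\otimes A$ consist of the sections whose $s_i$-component vanishes to order $v_i$ along $\sigma$ for each $i$. On a general fiber $\sG\cong\sO(-1)^{27}$, as this holds for a frame adapted to the splitting. For $s\in B$, let $\ell_s$ be the length of $R^1p_*\sG$ at $s$.
\end{setup}

\begin{lemma}\label{l.RR}
In Setup \ref{setup},
\begin{equation}\label{e.RR}
\sum_i\varphi(b_i)+\sum_s\ell_s=k\Big(5+\sum_i\binom{v_i}{2}\Big).
\end{equation}
\begin{itemize}
\item[(i)] If a point over $s$ has weight $\leq0$, then $\ell_s\geq2$.
\item[(ii)] In (i), assume also that $x\in U$ and that the strict transform $C'$ of the fiber is contracted, with $A\cdot C'=0$. Then $\ell_s\geq2+\sum\max(v_i-1,0)$.
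\item[(iii)] A fiber containing some $p_i$ contributes at least 3 to the left side of \eqref{e.RR}.
\end{itemize}
\end{lemma}

\begin{proof}
Riemann--Roch gives $\deg Rp_*(\sT\otimes A)=-5k+\sum\varphi(b_i)$. The direct image of $(\sT\otimes A)/\sG$ has degree $k\sum\binom{v_i}{2}$, and $p_*\sG=0$. This proves \eqref{e.RR}.

For (i), choose $p_i$ over $s$ with $b_i\leq0$ such that all points infinitely near to it have positive weight. Let $\Gamma=E_i-\sum E_j$ be the strict transform of its exceptional curve. Either $\Gamma=E_i$ or $L\cdot\Gamma<0$. In both cases $F|_\Gamma$ is nonconstant of nonpositive degree. Moreover,
$$\deg T\Gamma\otimes A(\Gamma)=(A-K_Y)\cdot\Gamma=1-\epsilon(b_i)+\sum(\epsilon(b_j)-1)\geq1.$$
Over a small disc around $s$, the sheaf $\sG(\Gamma)$ has no sections. So $H^0(\Gamma,\sG(\Gamma))$ injects into $H^1(\sG)$, which proves (i).

In (ii), the curves $\Gamma$ and $C'$ are disjoint by Lemma \ref{l.X}. Hence the surjection $H^1(\sG)\to H^1(C',\sG)$ kills the subspace just found. As $\sG|_{C'}\cong\bigoplus\sO(-v_i)$, we obtain (ii).

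For (iii), we may assume that all weights over $s$ vanish. It suffices to show $h^0(\sT|_\Gamma(-1))\geq3$. Otherwise $\sT|_\Gamma$, which has degree 0, is the sum of $\sO(2)\oplus\sO^r$, $r\leq25$, and a negative bundle. The improved bound \eqref{e.def} gives $\dim\Hom(\Gamma,X)\geq28$. So $r=25$ and this space is smooth at $F|_\Gamma$. Then curves of degree 0 sweep out a subset of dimension at least 26, which meets $U$, a contradiction.
\end{proof}

\section{Geometry of planes along a line}\label{s.planes}

Let $[z_0:z_1:w]$ be coordinates on $\BP^2$. Identify $\BP^1$ with $C=\{w=0\}$ so that $o=[1:0:0]$. Put $y_0=[0:0:1]$ and $C_0=\{z_1=0\}$.

\begin{definition}
Let $f$ be a line with $x=f(o)\in U$. A {\em plane along $f$} is a rational map $F:\BP^2\dasharrow X$, holomorphic along $C$, with $F|_C=f$. Its points of indeterminacy are its {\em base points}. It is {\em degenerate} if its image is a curve, that is, if it is the composition of $f$ with the projection from a point.
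\end{definition}

Planes are parametrized as follows. Let $0\to\sO\to\sA\to TX\to0$ be the Atiyah extension of $L$. A {\em $k$-jet} is an extension of $f$, and of a fixed isomorphism $f^*L\cong\sO(1)$, to the $k$-th infinitesimal neighborhood $C^{(k)}$ of $C$. The obstruction to prolonging a $(k-1)$-jet lies in $H^1(f^*\sA(-k))$. The prolongations form a torsor under $H^0(f^*\sA(-k))$, which vanishes for large $k$. So the jets of infinite order form an affine scheme of finite type. They pull back sections of $mL$ to formal sections of $\sO(m)$ along $C$, and these are polynomials. Thus the jets of infinite order are exactly the planes, and they form a rational family which is holomorphic along $C$. The construction also works as $f$ varies.

The translations $[z_0+\alpha w:z_1+\beta w:w]$ act freely on planes, translating their 1-jets. A linear complement to these translations in $H^0(f^*\sA(-1))$ defines a slice $\widehat P(f)$. Scaling $w$ makes it an affine cone with positive weights, whose vertex is its only degenerate member. Write $P(f)$ for its projectivization.

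Being a base point is a closed condition on pairs $(F,y)$, even as $f$ varies. Indeed, if $F$ is holomorphic at $y$, nearby planes send a small sphere around $y$ into a chart, and Hartogs' theorem applies. So the planes having a base point form a closed subcone $\widehat B(f)$, and the dimension of its projectivization $B(f)\subset P(f)$ is upper semicontinuous in $f$. A base point of a nondegenerate plane has weight $\leq0$, because a general line through it has positive degree.

If $f$ is standard, then $f^*\sA\cong\sO(1)^{18}\oplus\sO^{10}$, and a jet is determined by its 1-jet. We obtain
$$B(f)\subset P(f)\subset\dots\subset P_3(f)\subset P_2(f)\subset\BP^{15},$$
where $P_k(f)$, the set of $k$-jets, is cut out by forms of degree $\leq k$. Here $\BP^{15}=\BP(T_f^+/\C f'(o))$, where $T_f^+\subset T_xX$ is spanned by the positive summands of $f^*TX$. A nondegenerate plane is immersive along $C$, and corresponds to its tangent plane at $x$.

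\begin{lemma}\label{l.companion}
Let $f\in\sH_x$ be standard, with $x$ very general, and let $F\in B(f)$.
\begin{itemize}
\item[(i)] $F$ has only one base point, and all weights of its resolution vanish.
\end{itemize}
Translate the base point to $y_0$, and call $F|_{C_0}$ the {\em companion} of $F$.
\begin{itemize}
\item[(ii)] The companion is a line $g$ with $h^0(g^*TX(-2))\leq5$.
\item[(iii)] There is an irreducible $Z\subset B(f)$ of dimension at least 13 such that $F$ is a limit of general points of $Z$ whose companions converge to $g$.
\end{itemize}
\end{lemma}

\begin{proof}
Apply Lemma \ref{l.RR} to the pencil of lines through a general point of $C$. The right side of \eqref{e.RR} is 6, and some $\ell_s\geq2$. So all weights vanish. One member of the pencil is tangent to the hyperplane spanned by $s_2,\dots,s_{27}$. It contains no base point, and a tangent vector field gives a nonzero section of $\sG$ on it. So it contributes at least 1, and Lemma \ref{l.RR} (iii) leaves room for only one base point. This proves (i), and shows that $g$ is a line.

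Let $Y\to\BP^2$ be the minimal resolution of $F$. On $Y$ we have $\chi(F^*TX(-C))=4+9=13$, and $h^2$ vanishes by Serre duality and restriction to general lines. By the improved bound \eqref{e.def}, the space $\Hom(Y,X;C)$ has a component of dimension at least 14 through $F$. Its members near $F$ are planes with base point $y_0$. Their companions are their restrictions to the strict transform of $C_0$. This proves (iii).

A section of $F^*TX(-2C)$ is tangent to all general lines of $\BP^2$, hence zero. So $H^0(Y,F^*TX(-C))$, of dimension at least 14, injects into $H^0(f^*TX(-1))$. Its values at $o$ therefore span a space of dimension at least 13. It follows that $g^*TX$, of degree 18, has at least 13 positive summands. This proves (ii).
\end{proof}

Note that $F$ is determined by the tangent direction of its companion. The next lemma compares limits of lines taken in different families.

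\begin{lemma}\label{l.continue}
Let $(Z,a)$ be a normal germ. Let $g:Z\times\BP^1\dasharrow X$ be meromorphic, holomorphic along $Z\times\{o\}$ with value $x$, and nonconstant on $\{a\}\times\BP^1$. Suppose that $g$ is holomorphic along the fibers over points $a_\nu\to a$, and that the maps $g(a_\nu,\cdot)$ converge in $\sH_x$ modulo $\Aut(\BP^1,o)$. Then $g$ is holomorphic along $\{a\}\times\BP^1$.
\end{lemma}

\begin{proof}
The reparametrizations are equicontinuous at $o$ and have no constant limit. So we may assume that $g(a_\nu,\cdot)$ converges to a line $g_0$. Jets of high order at $o$ embed a neighborhood of $g_0$ in $\sH_x$ as a closed submanifold of a ball. The jets of $g$ give a holomorphic map from $Z$ to this ball. It takes values in the submanifold near $a_\nu$, hence everywhere. The resulting holomorphic family of lines agrees with $g$.
\end{proof}

\begin{lemma}\label{l.contract}
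Let $x$ be very general and let $f\in\sH_x$ satisfy $h^0(f^*TX(-2))\leq5$. Then a nondegenerate plane along $f$ contracts no line through $o$.
\end{lemma}

\begin{proof}
Suppose that a nondegenerate plane $F$ contracts $C_0$. Apply Lemma \ref{l.RR} to the pencil through $o$. By semicontinuity $\sum\max(v_i-1,0)\leq5$. On a general member of the pencil, the normal derivative of $F$ is a nonzero map from $\sO(1)$ to the normal bundle modulo torsion, and it vanishes at $o$. So $v_2\geq2$. Consequently,
$$\sum\binom{v_i}{2}\leq11,\qquad\sum\binom{v_i}{2}-\sum\max(v_i-1,0)\leq6.$$
The weights of the points on $C_0$ and its strict transforms add up to 1. Lemma \ref{l.RR} (i) gives $\sum\varphi(b_i)\leq14$, so exactly one of these weights is nonzero. Then Lemma \ref{l.RR} (ii) applies and gives $\sum\varphi(b_i)\leq9$.

Thus $F^*L\equiv H-E_{n+1}$, where $p_1,\dots,p_{n+1}$ is a chain of infinitely near points along $C_0$ and $n\geq1$. Choose $F$ with $n$ minimal, and translate $p_1$ to $y_0$. No other point on a strict transform of $C_0$ is blown up, since this would produce a curve of degree 0 through $x$.

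Use affine coordinates $(z,w)$, with $z_0=1$ and $z=z_1$. The strict transforms $V$ and $V'$ of the last two exceptional curves of the chain have coordinates $\zeta=zw^n$ and $zw^{n-1}$. They have degrees $1$ and $-1$. In a chart centered at $x$, the expansion of $F$ involves only monomials $z^iw^j$ with $j\leq ni$, and the terms with $j=ni$ give $F|_V$. All planes $G$ along $f$ whose expansion involves only such monomials form a closed cone $K$. Write $G_V(\zeta)$ for the sum of their terms with $j=ni$.

We claim that $G_V\neq0$ unless $G$ is the vertex of $K$. Such a $G$ is nondegenerate and contracts $C_0$, so it has a chain as above, of length $n'+1$. The chain starts at $y_0$. For otherwise $G$ is holomorphic at $y_0$, and its coefficients of $z^i$, which are polynomials in $w$, would all vanish. If $G_V=0$, then $n'<n$. This proves the claim.

On the resolution $Y$ of $F$, let $D$ be the total transform of $C_0$ minus $E_{n+1}$. It is effective and contains $V$, $V'$ and the strict transform of $C_0$. We have $\chi(F^*TX(-D))=18$, and $h^2=0$ as before. So $\Hom(Y,X;D)$ has dimension at least $18=\dim\sH_x$. Restricting to $C$, we find a curve of maps $F_s$ through $F$ in this space with $F_s(z,0)=f(\alpha_sz)$.

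The planes $G_s(z,w)=F_s(z/\alpha_s,w)$ belong to $K$. They do not all lie in the scaling orbit of $F$. Indeed, if $F_s(z,w)=F(\alpha_sz,\beta_sw)$ with $\beta_s$ near 1, restriction to $V$ and $V'$ gives $\alpha_s\beta_s^n=\alpha_s\beta_s^{n-1}=1$, so $F_s=F$. Hence $K$ has a closed subcone of dimension at least 2 on which $G_V(\zeta)=F_V(\lambda\zeta)$ with $\lambda\in\C$. A fixed coefficient of $G_V$ that is nonzero for $F$ must vanish on this subcone away from the vertex. There $G_V=0$, contradicting the claim.
\end{proof}

\begin{proposition}\label{p.intersect}
Let $f$ be as in Lemma \ref{l.contract}. Let $W$ be a compact irreducible variety parametrizing lines through $x$ modulo $\Aut(\BP^1,o)$, in a finite-to-one manner. If $f$ belongs to this family and $B(f)\neq\emptyset$, then $\dim W+\dim B(f)\leq15$.
\end{proposition}

\begin{proof}
The parametrized members of $W$ form a constructible set $\widehat W\subset\sH_x$, of dimension $\dim W+2$ at $f$. Let $C_1=\{z_1=w\}$. Restriction to $C_1$ maps a Zariski neighborhood of the vertex of $\widehat B(f)$ to the 18-dimensional manifold $\sH_x$, and sends the vertex to $f$. Suppose the inequality fails. Then there is a closed algebraic curve $D\subset\widehat B(f)$ whose general member $F$ has no base point on $C_1$ and satisfies $F|_{C_1}\in\widehat W$. After passing to a normal finite cover of $D$, choose a base point $[\alpha:\beta:1]$ of $F$ depending holomorphically on $F$.

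No member of $D$ contracts $C_1$, by Lemma \ref{l.contract}. Apply Lemma \ref{l.continue} to the product of $D$ and the pencil through $o$, using the compactness of $W$. It shows that no member of $D$ has a base point on $C_1$. So $\beta\neq1$ on $D$.

Near a point at infinity of $D$, after a base change, write $F=F^0(z_0,z_1,\lambda w)$, where $\lambda\to\infty$ and $F^0$ tends to a nondegenerate plane. The line $C_1$ corresponds to $\{z_1=w/\lambda\}$, which tends to $C_0$. By the same two lemmata, the limit plane has no base point on $C_0$. So $\beta/\lambda$ has a nonzero limit, and $\beta\to\infty$. Thus $\beta$ is a nonconstant meromorphic function on a compact curve that omits the value 1, a contradiction.
\end{proof}

\section{Absence of base points}\label{s.free}

The aim of this section is the following.

\begin{theorem}\label{t.free}
The space of lines on $X$ has a component whose general member $f$ satisfies $B(f)=\emptyset$.
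\end{theorem}

We start with two consequences of generic smoothness. The second is an intrinsic version of Landsberg's theorem on lines of high contact \cite{La}.

\begin{lemma}\label{l.general}
Let $f$ be a very general member of a component of the space of lines.
\begin{itemize}
\item[(i)] If a plane $F$ along $f$ is a morphism, then $H^1(F^*TX(-1))=0$. Hence $P(f)\setminus B(f)$ is empty or of dimension 10.
\item[(ii)] A component of $P_k(f)$ of codimension at most $k-3$ in $\BP^{15}$ is contained in $P(f)$.
\end{itemize}
\end{lemma}

\begin{proof}
By generic smoothness, each first order deformation of $f$ extends to any morphism $\BP^2\to X$, and to any $k$-jet, along $f$.

In (i), blow up $o$ to get $p:Y\to\BP^1$ with exceptional curve $\sigma$. All fibers are free, so $R^1p_*F^*TX(-\sigma)=0$. The bundle $p_*F^*TX(-\sigma)$ is generated by global sections at the point corresponding to $C$. So its twist by $\sO(-1)$ has no $H^1$, which is the required vanishing. The morphisms along $f$ thus form a manifold of dimension 13, on which translations and scalings have 3-dimensional orbits.

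For (ii), it suffices to show that a $k$-jet $F$, $k\geq3$, with nonzero obstruction $\theta\in H^1(f^*\sA(-k-1))$ lies only on components of codimension at least $k-2$. Let $K_j\subset H^0(f^*\sA(-1))$ be the space of leading terms of the sections of $F^*\sA$ on $C^{(j)}$ that vanish on $C$. Then $K_k$ is the Zariski tangent space to the scheme of $k$-jets. Note that for $j\geq4$, no nonzero element of $H^1(f^*\sA(-j))$ is killed by all linear forms $l(z_0,z_1)$.

The vector field $l\,\partial/\partial w$ gives a section of $F^*\sA$ on $C^{(k-1)}$. Its obstruction to extending to $C^{(k)}$ is $(k+1)l\theta$, which is nonzero for some $l$. Subtracting a section on $C^{(k)}$ with the same restriction to $C$, we see that $K_k\neq K_{k-1}$. Similarly, let $j\geq4$ and let $\eta$ represent an element of $K_{j-1}\setminus K_j$. For some $l$, the section $l\eta/w$ on $C^{(j-2)}$ does not extend to $C^{(j-1)}$, so $K_{j-1}\neq K_{j-2}$. Thus $K_j\neq K_{j-1}$ for $3\leq j\leq k$.
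\end{proof}

\begin{definition}
Let $f$ be as in Lemma \ref{l.companion} and let $Z\subset B(f)$ be irreducible, with normalization $Z^\nu$. The base point varies holomorphically on the normalized cone over $Z$. So the companions form a meromorphic family over $Z^\nu$, holomorphic near $o$. A point of $Z^\nu$ is {\em regular} if this family is holomorphic along the whole fiber. The other points form the {\em boundary} of $Z$.
\end{definition}

By Lemma \ref{l.continue}, a limit of regular points whose companions converge is regular. We use this repeatedly.

\begin{proposition}\label{p.complete}
Let $f$ be as in Lemma \ref{l.general}, with $j:=\dim B(f)\in\{13,14\}$. Then some irreducible $Z\subset B(f)$ of dimension at least $16-j$ has empty boundary.
\end{proposition}

\begin{proof}
Let $\fF$ consist of the components of $B(f)$, together with the 13-dimensional components of the images of the boundaries of the 14-dimensional ones. By Lemma \ref{l.companion} (iii), all members have dimension 13 or 14. Moreover, each point of $B(f)$ is the image of a regular point of some member. Indeed, the variety in Lemma \ref{l.companion} (iii) either belongs to $\fF$, or lies in a 14-dimensional member and is not contained in the image of its boundary.

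\smallskip
{\em Step 1: degree bounds.} By Lemma \ref{l.general}, a nonzero cubic $h_3$ vanishes on $P_3(f)$, and the hypersurfaces contained in $P_4(f)$ are those contained in $B(f)$. Let $h_4$ be a general quartic vanishing on $P_4(f)$. If $j=13$, the members of $\fF$ are components of the complete intersection $\sV=\{h_3=h_4=0\}$, of degree 12. In this case let $\mu(Z)$ be the multiplicity of $\sV$ along $Z$.

Let $j=14$, and let $d\leq3$ be the total degree of the 14-dimensional members. Removing the common factors of $h_3$ and $h_4$, we see that the other components of $B(f)$ have total degree at most $(3-d)(4-d)$. Let $Z$ be a 14-dimensional member. The tangent vectors at $o$ of its companions fill a cone of dimension 15. So the type $v$ of a general companion has at least 15 positive entries, and $\sum\binom{v_i}{2}\leq6$. Apply Lemma \ref{l.RR} to the companions over the inverse image in $Z^\nu$ of a general $\BP^2\subset\BP^{15}$, with $k=\deg Z$. By Lemma \ref{l.continue}, each boundary point on this curve gives a fiber that is blown up. So there are at most $\frac{11}{3}\deg Z$ such points. Thus the union $\sV'$ of the 13-dimensional members has degree at most
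$$\lfloor11d/3\rfloor+(3-d)(4-d)\leq11.$$
In this case let $\mu(Z)$ be the sum of the multiplicities of $h_3$ and of $\sV'$ along $Z$.

In both cases $\mu\leq2j-14$. If equality holds at some point, all members of $\fF$ are cones with vertex at that point.

\smallskip
{\em Step 2: if $Z$ has nonempty boundary, there is an irreducible $Z'\subsetneq Z$ with $\dim Z'+\mu(Z')\geq\dim Z+\mu(Z)$.} Let $\gamma$ be the local branch of $Z$ at a boundary point. Let $\beta$ be the branch of a member of $\fF$ at a regular point with the same image. By Lemma \ref{l.continue}, $\gamma\not\subset\beta$. A component of $\gamma\cap\beta$ is a branch of a subvariety $Z'\subset Z$ of codimension $c\in\{1,2\}$. Move to a general point of this component and take it as the origin of $\C^{15}$. Replace $\gamma$ and $\beta$ by irreducible branches there that contain the component.

Suppose $j=13$. For a general 2-dimensional subspace $\Pi\subset\C^{15}$, consider the germ
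$$\{(a,s)\in\gamma^\nu\times\Pi\ :\ a+s\in\sV\}.$$
It is finite over $\gamma^\nu$ and is defined by two equations in a normal germ. So its components dominate $\gamma^\nu$, and it is connected in codimension one by Grothendieck's connectedness theorem (\cite{SGA}, Expos\'e XIII). It has the component $s=0$, and other components on which $a+s\in\beta$. If $c=2$, these meet the first in codimension 2, so there is a further component. Hence, for general $a$, the plane $a+\Pi$ meets $\sV$ near the origin in at least $c$ points besides $a$. This gives $\mu(Z')\geq\mu(Z)+c$.

Suppose $j=14$. If $\dim\beta=14$, then $c=1$ and the branch $\beta$ raises the multiplicity of $h_3$. If $\dim\beta=13$, it raises the multiplicity of $\sV'$. If moreover $c=2$, take a general 1-dimensional subspace $\Pi$. The set of $(a,s)\in\gamma\times\Pi$ with $a+s\in\beta$ has dimension greater than $\dim Z'$, so it contains points near the origin with $s\neq0$. Counting the zeros of $h_3$ on $a+\Pi$ shows that the multiplicity of $h_3$ rises as well.

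\smallskip
{\em Step 3.} Start with a component of dimension $j$ and iterate Step 2. We reach $Z$ with empty boundary and $\dim Z+\mu(Z)\geq j+1$. If $\mu(Z)<2j-14$, we are done.

Otherwise all members of $\fF$ are cones with a common vertex. The normalization of a cone has a single point over the vertex. Choose $Z\in\fF$ for which this point is regular. We claim that every $a\in Z^\nu$ is regular. Choose a regular point $a_1$ of some $Z_1\in\fF$ with the same image. The component of $Z^\nu\times_{\BP^{15}}Z_1^\nu$ through $(a,a_1)$ is invariant under the homotheties at the vertex, so it contains the point over the vertex. Hence both coordinates of its general point are regular, and they have the same companion. Letting this point tend to $(a,a_1)$ proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.free}]
Assume the contrary. Let $j$ be the minimum, over all components, of $\dim B(f)$ for a general member $f$. By Proposition \ref{p.standard} and Lemma \ref{l.companion}, $13\leq j\leq15$. Take a very general $f$ attaining the minimum, and put $x=f(o)$. By semicontinuity, $\dim B(g)\geq j$ for all $g\in\sH_x$.

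If $j\leq14$, Proposition \ref{p.complete} gives a compact family $W=Z^\nu$ of companions with $\dim W\geq16-j$. Its members satisfy Lemma \ref{l.companion} (ii). This contradicts Proposition \ref{p.intersect}.

Suppose $j=15$. Each connected component $\sH'$ of $\sH_x$ contains a standard line $g$, and $\widehat B(g)=\C^{16}$. The coordinates of the base point are holomorphic and homogeneous of degree 1 on $\C^{16}$, hence linear. The lines through $o$ in the planes along $g$ form a meromorphic family, parametrized by their tangent directions in $\BP T_g^+$. It is holomorphic exactly off the hyperplane $\Lambda$ of lines through a base point. Its holomorphic members are dense in $\sH'/\Aut(\BP^1,o)$ for dimension reasons, and they exhaust it by Lemma \ref{l.continue}. So the tangent direction identifies $\sH'/\Aut(\BP^1,o)$ with $\BP T_g^+\setminus\Lambda$.

The tangent direction of the companion depends linearly on $F\in B(f)=\BP^{15}$. It follows that the boundary of any positive-dimensional linear subspace of $B(f)$ is a hyperplane in it. Let $Z_0=B(f)$ and let $Z_{i+1}$ be the boundary of $Z_i$. Take $F\in Z_3$, and $Z$ as in Lemma \ref{l.companion} (iii). As $\dim Z_3=12$, we have $Z\subset Z_i$ and $Z\not\subset Z_{i+1}$ for some $i\leq2$. Then $F$ is a regular point of $Z_i$ by Lemma \ref{l.continue}, a contradiction.
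\end{proof}

\section{Proof of Theorem \ref{t.main}}\label{s.proof}

We recall the following consequence of Ochiai's theory \cite{Oc}, used in the same way in \cite{HM98}. The normal Cartan connection depends holomorphically on parameters, so its curvature vanishes on all fibers once it vanishes on a dense set of them.

\begin{theorem}\label{t.Ochiai}
Let $R$ be an irreducible Hermitian symmetric space of compact type and rank at least 2. Let $\sN\to Z$ be a submersion, with a holomorphic family of subvarieties of the projectivized vertical tangent spaces, each projectively isomorphic to the VMRT of $R$. Assume that for a dense set of fibers this structure is locally isomorphic to that of $R$. Then locally on $\sN$ there is a holomorphic map to $R$ which is an open embedding on each fiber and preserves the structures. Any such embedding of a connected open subset of $R$ into $R$ extends to an automorphism.
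\end{theorem}

\begin{proof}[Proof of Theorem \ref{t.main}]
Let $\sH$ be a component as in Theorem \ref{t.free}. Take a very general $f\in\sH$ and put $x=f(o)$. Let $\sM\to\sX$ be the space of pointed lines in the fibers of $\pi$, modulo reparametrization. It is a submersion, and its fiber $\sM_y$ over $y\notin X$ is isomorphic to $\Sigma$.

The set $P(f)$ is nonempty, because it contains the limits of the jets of planes along deformations of $f$ to $X_t$. All its members are morphisms. By Lemma \ref{l.general} (i) and $H^0(F^*TX(-2))=0$, they form a compact 10-dimensional submanifold of $\BP^{15}$, and they deform with $f$ in $\sX$. So for $g\in\sM$ near $f$, we get a holomorphic family of compact submanifolds $P(g)$ in the projectivized vertical tangent spaces of $\sM\to\sX$. Off the central fiber, these are the VMRT's $\Sigma'$ of $\Sigma$. By Theorem \ref{t.HM}, each $P(g)$ is biholomorphic to $\Sigma'$, hence is an isomorphic linear projection of $\Sigma'\subset\BP^{15}$. As the secant lines of $\Sigma'$ fill $\BP^{15}$, it is projectively isomorphic to $\Sigma'$.

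Theorem \ref{t.Ochiai} now gives open embeddings $d_y$, from neighborhoods in $\sM_y$ to $\Sigma$, depending holomorphically on $y\in\sX$ near $x$. Let $\tau_y$ send a pointed line to its tangent direction. For $y\notin X$, the map $\tau_y\circ d_y^{-1}$ is induced by a linear isomorphism $A_y:\C^{27}\to T_yX_{\pi(y)}$. Passing to a normalized limit, we see that $\tau_x\circ d_x^{-1}$ is induced by a nonzero linear map $A:\C^{27}\to T_xX$.

The lines of $\sH$ through $x$ form a connected subset of $\sM_x$. Indeed, for a very general line $g$ in any of its components, the pencils through $x$ in the planes along $g$ sweep out a compact subset of that component. This subset is the limit of the cones of lines through a point in $\sM_y\cong\Sigma$. Any two such cones meet, and so do their limits. Since $\sM_x$ is smooth, the VMRT of $\sH$ at $x$ is irreducible. It is the closure of $A(\Sigma)$, and spans the image of $A$.

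We claim that $A$ is invertible. Otherwise these spans define a saturated subsheaf $D\subsetneq TX$. Its Frobenius bracket vanishes on the tangent lines of the VMRT, by Proposition 1.2.1 of \cite{HM99}, whose proof is local along a standard curve. These tangent lines span $\wedge^2D_x$, so $D$ is integrable. A general line of $\sH$ is tangent to $D$ and avoids its singularities. By the Bott connection, $\det(TX/D)$ has degree 0 on this line, so it is trivial. This gives a nonzero holomorphic form of positive degree on $X$, contradicting Lemma \ref{l.X}.

A projective isomorphism is determined by the images of 28 points in general position. So $A_y$, taken up to scalars, extends holomorphically as an isomorphism to a neighborhood of $x$ in $\sX$. Apply Theorem \ref{t.Ochiai} with $R=\bS$ to the varieties $A_y(\Sigma)$. We obtain a holomorphic map from a neighborhood of $x$ to $\bS$ which is an open embedding on each fiber. For $t\neq0$, it extends to isomorphisms $X_t\to\bS$ depending holomorphically on $t$.

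Pull back the vector fields of $\bS$. They are defined on $\sX\setminus X$ and near the point $x$ of the irreducible hypersurface $X$, so they extend to $\sX$ by Hartogs' theorem. Thus the simply connected group ${\rm E}_7$ acts on $X$, and the isotropy algebra at $x$ is that of $P_7$. The orbit of $x$ is open and isomorphic to $\bS$. Being compact, it is all of $X$.
\end{proof}

\end{document}
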